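\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\modd}{mod}
\newcommand{\oHom}{\overline{\Hom}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
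\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\newtheorem*{Definition}{Definition}

\begin{document}

\title[The Growth of Tame Algebras]{Tame Algebras Are of Domestic, Linear or Exponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16G60; Secondary 16G70, 14A22}

\begin{abstract}
We prove that a tame finite-dimensional algebra over an algebraically closed field is domestic, of linear growth, or of exponential growth. In particular, polynomial growth implies linear growth, and intermediate growth does not occur. The proof attaches noncommutative curves to homogeneous tubes. A singular point on one of these curves produces exponentially many one-parameter families of modules. If there is no such point, the families are counted by vector bundles on boundedly many weighted curves of Euler characteristic zero.
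\end{abstract}

\maketitle

\section*{Introduction}
Throughout, $A$ is a finite-dimensional algebra over an algebraically closed field $k$ of arbitrary characteristic. Modules are finite-dimensional unless the context says otherwise. If $A$ is tame, we let $\mu_A(d)$ be the least number of one-parameter families that contain almost all indecomposable $A$-modules of dimension $d$, and we put
\[ \beta_A(d) := \mu_A(1)+\cdots+\mu_A(d).\]

\begin{Definition} A tame algebra $A$ has {\it polynomial growth} if $\mu_A(d)=O(d^{n-1})$ for some integer $n\ge 0$. The least such $n$ is denoted $\gamma_A$. The algebra is {\it domestic} if $\gamma_A\le 1$, and has {\it linear growth} if $\gamma_A\le 2$. It has {\it exponential growth} if there is $c>0$ with $\beta_A(d)\ge 2^{cd}$ for all large $d$. \end{Definition}

\noindent
Polynomial growth was introduced by Skowro\'nski \cite{Sk1}. Ringel's tubular algebras \cite{Ri} have $\gamma_A=2$, and no larger value has been observed. Polynomial growth is known to imply linear growth for strongly simply connected algebras \cite{Sk3} and for standard self-injective algebras \cite{Sk2}; a classification covering all self-injective algebras of polynomial growth is stated in \cite{Sk4}. Non-domestic string algebras have exponential growth, with asymptotics determined in \cite{EKM}. These results rest on explicit descriptions of the algebras or of their modules. For arbitrary algebras, Farnsteiner \cite{Fa} showed that $\gamma$ increases by at most $1$ under split descent and separable ascent. To our knowledge it has remained open which values $\gamma_A$ can take, and whether a tame algebra can grow faster than every polynomial without growing exponentially. We answer both questions.

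\begin{thm*} Let $A$ be a tame algebra. Then exactly one of the following holds:
\begin{enumerate}
\item $A$ is domestic.
\item There are $c,C>0$ such that $\mu_A(d)\le Cd$ and $\beta_A(d)\ge cd^2$ for all large $d$.
\item $A$ has exponential growth.
\end{enumerate}
In particular, every algebra of polynomial growth has linear growth. \end{thm*}

\noindent
We start from finitely many homogeneous tubes, supplied in Section 1 by Crawley-Boevey's theory of generic modules. Section 2 shows that the modules cogenerated by these tubes behave like vector bundles on a curve on which the tubes are points. Each such module determines an order over an affine curve. In Section 3 we prove that $A$ has exponential growth if one of these orders is not hereditary. Section 4 treats the remaining case. The key fact there is that any finite set of families is cogenerated by at most $n_A$ of its members, where $n_A$ is the number of simple $A$-modules. The count is carried out in Section 5.

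Several ingredients have precursors. Our modifications generalize the universal extensions by tubes that Lenzing and de la Pe\~na \cite{LP} use to recover a weighted projective line from a separating tubular family. Our tubes need be neither standard nor separating. Recovering a curve from an algebra of Laurent series is the idea of the Krichever correspondence, cf.\ \cite{Mu}. The use of highly divisible matrices in Proposition \ref{cone} is in the spirit of Maranda \cite{Ma}. The proof of Theorem \ref{her} is guided by Drozd's work \cite{Dr} on finite length modules over orders.

\section{Families and Tubes}
We write $D$ for the $k$-dual, $\tau$ for the Auslander--Reiten translation, and $\hom$ for $\dim_k\Hom$. A {\it generic module} is an infinite-dimensional indecomposable module of finite {\it endolength}, that is, of finite length over its endomorphism ring. We use the following results of Crawley-Boevey, see \cite[\S5]{CB1} and, for (4), \cite[\S5]{CB2}.

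\begin{Theorem} \label{CB} Let $A$ be tame. For each generic module $G$ there are $0\ne f\in k[x]$ and an $(A,k[x]_f)$-bimodule $X_G$, free over $k[x]_f$ of rank equal to the endolength of $G$, such that the following statements hold:
\begin{enumerate}
\item $X_G\otimes k(x)\cong G$, and $X_G\otimes-$ preserves indecomposability, non-isomorphy and almost split sequences.
\item In each dimension, almost all indecomposable modules have the form $G[\lambda,n]:=X_G\otimes k[x]/(x-\lambda)^n$.
\item $\mu_A(d)$ is the number of generic modules whose endolength divides $d$. The algebra is domestic if and only if it has finitely many generic modules.
\item $G$ is determined by the function $Y\mapsto \dim_{k(x)}\Hom_A(Y,G)$ on $\modd_A$. \hfill $\square$
\end{enumerate} \end{Theorem}

\noindent
We shall count families by means of field automorphisms. Let $\KK$ be an algebraically closed extension of $k$ of infinite transcendence degree, and put $\Gamma:=\Aut(\KK/k)$. This group acts by twisting on the isoclasses of modules over $A_\KK:=A\otimes_k\KK$. A module is {\it moving} if its orbit is infinite. The same term will be used for vector bundles.

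\begin{Lemma} \label{orb} If $A$ is tame, then so is $A_\KK$, and $\mu_{A_\KK}=\mu_A$. An indecomposable $A_\KK$-module is defined over $k$ or has the form $G[\zeta,n]$ with $\zeta\in\KK\smallsetminus k$. For fixed $G$ and $\zeta$, the $G[\zeta,n]$ form a homogeneous tube. The moving indecomposables of dimension $d$ form exactly $\mu_A(d)$ orbits, one for each pair $(G,n)$ of that dimension. \end{Lemma}

\begin{proof} In bounded dimension, the following are first-order statements with parameters in $k$: given families and a given finite list contain all indecomposables; their members are indecomposable, and pairwise non-isomorphic apart from given exceptions; given sequences between them are almost split. So is the existence of such a cover by a prescribed number of families, once the degrees of their entries and the length of the list are bounded. Each of these holds over $k$ if and only if it holds over $\KK$. Finally, $\Gamma$ is transitive on $\KK\smallsetminus k$. \end{proof}

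\noindent
Let $I$ be a finite set, $O:=k[[t]]^I$, and $\fl O$ the category of $O$-modules of finite length. Let $\Theta:\fl O\lra\modd_A$ be an exact $k$-linear functor with essential image $\cE$. We write
\[ E_n=\bigoplus_{i\in I}E^i_n:=\Theta(O/t^n),\]
and denote by $u:E_n\lra E_{n+1}$ and $p:E_{n+1}\lra E_n$ the canonical injections and surjections, so that $up=t=pu$. A module is {\it $\cE$-free} if it has no non-zero summand in $\cE$. Let $J$ be the ideal of those maps in $\cE$ that factor through an $\cE$-free module.

\begin{Definition} We call $\Theta$ a {\it tube system} if
\begin{enumerate}
\item[(T1)] $\Theta$ preserves indecomposability, non-isomorphy and almost split sequences,
\item[(T2)] $J$ is nilpotent, and $\Hom_A(\Theta T,\Theta T')=\Theta\Hom_O(T,T')\oplus J(\Theta T,\Theta T')$,
\item[(T3)] the functions $\rho_i(Y):=\lim_n\hom(Y,E^i_n)/n$, $i\in I$, are pairwise distinct.
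\end{enumerate} \end{Definition}

\begin{Lemma} \label{ext} Assume {\rm (T1)}, and let $N$ be $\cE$-free. Then every map $E_n\lra N$ extends along $u$, and every map $N\lra E_n$ lifts along $p$. \end{Lemma}

\begin{proof} The almost split sequences allow us to write $g:E_n\lra N$ as $g'u+g''p$ with $g'':E_{n-1}\lra N$. By induction $g''=g'''u$, whence $g=(g'+g'''p)u$. The second claim is dual. \end{proof}

\begin{Remarks} (1) A map $O/t^n\lra T$ in $\fl O$ that extends along all powers of $u$ is zero. Hence, in a tube system, a map $E_n\lra\Theta T$ lies in $J$ if and only if it extends along all powers of $u$. It follows that tube systems can be restricted to subsets of $I$ and extended to $\KK$.

(2) The dual $D\Theta D$ of a tube system is a tube system for $A^{\rm op}$. For (T3), note that the functions $\hom(-,E)$ and $\hom(E,-)$ determine each other linearly by the Auslander--Reiten formula. \end{Remarks}

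\begin{Proposition} \label{tubes} Let $A$ be tame, and let $G_i$, $i\in I$, be pairwise non-isomorphic generic modules. For $(\lambda_i)$ in a dense open subset of $k^I$, the functor $(T_i)\mapsto\bigoplus_iX_{G_i}\otimes T_i$, with $x$ acting on $T_i$ as $\lambda_i+t$, is a tube system. \end{Proposition}

\begin{proof} We have $\rho_i(Y)=\dim_{k(x)}\Hom_A(Y,G_i)$, so Theorem \ref{CB} gives (T3) and (T1). Write $X_i$ for the bimodules and $R_i$ for their base rings. Then $\Hom_A(X_i\otimes T,X_j\otimes T')$ is the space of solutions in $\Hom_k(T,T')$ of a linear system whose matrix $B_{ij}$ has entries in $R_i\otimes_kR_j$. The solutions in $R_i\otimes_kR_j$ itself form a finitely generated module $H_{ij}$ of bimodule maps $X_i\lra X_j\otimes_kR_i$. Its generators take values in $Y_j\otimes_kR_i$ for a finite-dimensional $A$-submodule $Y_j\subseteq X_j$. Hence the image $J_0$ of $H_{ij}\otimes\Hom_k(T,T')$ consists of maps factoring through powers of $Y:=\bigoplus_jY_j$.

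For general $(\lambda_i)$, the module $Y$ is $\cE$-free, and each $B_{ij}$ is equivalent to a diagonal matrix over the local ring of $(\lambda_i,\lambda_j)$. For $i\ne j$ the entries are $0$ and $1$, so all maps lie in $J_0$. For $i=j$ there are further entries $(x\otimes1-1\otimes x)^{e_a}$ with $e_a\ge1$. Here we use that the local ring of the diagonal is a discrete valuation ring. In particular,
\[ \hom(E^i_1,E^i_n)=cn+\sum_a\min(e_a,n)\]
for some $c$. Applying $\Hom_A(E^i_1,-)$ to the almost split sequences, we see that there is exactly one exponent $e_a$, and that it equals $1$. Thus $\Hom_A(\Theta-,\Theta-)/J_0\cong\Hom_O(-,-)$ as bifunctors.

By Lemma \ref{ext}, maps in $J$ extend along all powers of $u$, so they vanish in this quotient. Hence $J=J_0$. The endomorphism of the bifunctor $\Hom_O$ induced by $\Theta$ is multiplication by an element of $O$. This is a unit, because the identity of $E^i_1$ is not in $J$. Finally, all composites $Y\lra\Theta T\lra Y$ are radical maps, so $J$ is nilpotent. \end{proof}

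\section{Modifications}
In this section and the next we fix a tube system. Put $\Pi=\bigoplus_i\Pi^i:=\bigcup_nE_n$. Let $\fe$ be the ideal of those maps in $\modd_A$ that factor through a finite power of $\Pi$, and write
\[ [U,N]:=\Hom_A(U,N)/\fe(U,N).\]
By Lemma \ref{ext}, every map from $\cE$ to an $\cE$-free module lies in $\fe$, and $\fe$ agrees with $J$ on $\cE$. Consequently, the ideal $\fj\subseteq\End_A(\Pi)$ of endomorphisms with finite-dimensional image is nilpotent. We define $O$-modules
\[ H(N):=\Hom_A(N,\Pi)/\fj\Hom_A(N,\Pi),\qquad VN=\bigoplus_{i\in I}V_iN:=DH(N).\]
Note that $\fj\Hom_A(N,\Pi)=\bigcup_n\fe(N,E_n)$. The functor $V$ is covariant and annihilates $\fe$.

\begin{Lemma} \label{V} The following statements hold:
\begin{enumerate}
\item $VN$ is finitely generated, and torsion-free if $N$ is $\cE$-free. Moreover, $V\Theta\cong{\rm id}$.
\item $\Hom_A(U,E_n)$ maps onto the $t^n$-torsion of $H(U)$. Equivalently, $\Hom_A(U,T)\lra\Hom_O(VU,VT)$ is onto for $T\in\cE$. If $q:U\lra E_n$ satisfies $Vq=0$, then $u^jq\in\fe$ for large $j$.
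\item Let $f:N\lra N'$ be such that $Vf$ is injective. Then every map $N\lra\Pi$, and hence every map in $\fe$ starting at $N$, factors through $f$. In particular, $f$ is injective if $N$ embeds into a power of $\Pi$.
\end{enumerate} \end{Lemma}

\begin{proof} The $t^n$-torsion of $\Hom_A(N,\Pi)$ is $\Hom_A(N,E_n)$, so this module is artinian. By Lemma \ref{ext}, it is divisible if $N$ is $\cE$-free, and its submodule $\fj\Hom_A(N,\Pi)$ is always divisible. By (T2), $H(\Theta T)=\Hom_O(T,O[t^{-1}]/O)$. Now (1) and (2) follow by Matlis duality.

In (3), the image of $\Hom_A(N',\Pi)$ is an $\End_A(\Pi)$-submodule of $\Hom_A(N,\Pi)$ that maps onto $H(N)$. Since $\fj$ is nilpotent, it is the whole module. \end{proof}

\noindent
Let $\cS$ be the category of $\cE$-free modules that embed into a power of $\Pi$. By (3), $VN\ne0$ for $0\ne N\in\cS$. We put $V_tN:=(VN)[t^{-1}]$. A {\it lattice} is a finitely generated $O$-submodule spanning $V_tN$.

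Suppose that $N$ embeds into a power of $\Pi$. Then every map from $N$ to an injective module lies in $\fe$. The Auslander--Reiten formula $\Ext^1_A(U,N)\cong D\oHom(N,\tau U)$, whose pairing we write $\langle\,,\rangle$, therefore identifies $D[N,\tau U]$ with a subspace of $\Ext^1_A(U,N)$. The translation $\tau$ induces a self-equivalence of $\cE/J\simeq\fl O$ fixing all isoclasses. By induction on $n$, we may thus identify $\tau E_n$ with $E_n$ so that $\tau(u)\equiv u$ modulo $J$. For $v\in VN$, define
\[ \xi_n(v)\in\Ext^1_A(E_n,N)\quad\text{by}\quad\langle\xi_n(v),q\rangle=v(q).\]
These classes are natural in $N$. They satisfy
\begin{equation}\label{xi} \xi_{n+1}(v)u=\xi_n(v),\qquad \xi_n(v)J=0,\qquad \xi_n(v)=0\iff v\in t^nVN,\end{equation}
the last statement being a consequence of Lemma \ref{V}(2).

\begin{Proposition} \label{mod} Let $N\in\cS$, and let $L\supseteq VN$ be a lattice. There is an exact sequence
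\[ 0\lra N\stackrel{\iota}{\lra}N_L\stackrel{\pi}{\lra}T\lra0\]
with $N_L\in\cS$ and $T\in\cE$, such that the following statements hold:
\begin{enumerate}
\item $V$ transforms it into $0\lra VN\lra L\lra L/VN\lra0$.
\item A map $f:N\lra N'$ in $\cS$ with $(Vf)L\subseteq VN'$ extends to $N_L$.
\item The modules $N(n):=N_{t^{-n}VN}$ can be chosen to form an ascending chain. If $f:U\lra N(n)$ satisfies $(Vf)VU\subseteq t^{-b}VN$ with $0\le b\le n$, then there is $f_0:U\lra N(b)$ with $f-f_0\in\fe(U,N(n'))$ for large $n'$.
\end{enumerate} \end{Proposition}

\begin{proof} Choose bases of the $V_iN$, consisting of elements $v_a\in V_{i(a)}N$, such that $L=\bigoplus_aOt^{-n_a}v_a$. Put $T:=\bigoplus_aE^{i(a)}_{n_a}$, and take the extension with class $\xi=(\xi_{n_a}(v_a))_a$.

(1) Let $q:N\lra E_n$ and $j\ge\max n_a$. For every $g:E_{n+j}\lra\tau T$ we have $gu^j\in J$, so that $\langle u^jq\xi,g\rangle=\langle\xi,gu^jq\rangle=0$. Hence every map $N\lra\Pi$ extends to $N_L$. It follows that $N_L$ embeds into a power of $\Pi$, and that $0\lra VN\lra VN_L\lra VT$ is exact. As $\iota\xi=0$, \eqref{xi} yields $v_a=t^{n_a}v_a'$ with $v'_a\in V_{i(a)}N_L$. The $v'_a$ span a copy of $L$, and $L/VN$ has the same length as $VT$. This proves (1). Since $VN_L$ is torsion-free, $N_L$ is $\cE$-free.

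(2) By \eqref{xi} we have $f\xi=0$.

(3) Use a fixed basis, and put $T_n:=\bigoplus_aE_n^{i(a)}$. By \eqref{xi}, $N(n)$ is the preimage of $T_n\subseteq T_{n+1}$ in $N(n+1)$. Lemma \ref{V}(2) provides $q:U\lra T_b$ with $V(\pi f-q)=0$. It also shows that, as a map into $T_{n'}$ for large $n'$, we have $\pi f-q=wq'$ with $w\in J$. By \eqref{xi}, $w$ lifts to a map $\tilde w$ into $N(n')$, and $\tilde w\in\fe$. Take $f_0:=f-\tilde wq'$. \end{proof}

\noindent
We call $N_L$ a {\it modification} of $N$. For $U,N\in\cS$ we put
\[ \Lambda(U,N):=\bigcup_nV(\Hom_A(U,N(n)))\subseteq\Hom_O(V_tU,V_tN).\]

\begin{Corollary} \label{cat} The following statements hold:
\begin{enumerate}
\item The spaces $\Lambda(U,N)$ do not depend on the choice of bases. They are the morphism spaces of a category in which each $\iota:N\lra N_L$ is invertible.
\item $\Lambda(U,N)\cap\Hom_O(VU,VN)=V(\Hom_A(U,N))$.
\item $\Lambda(U,N)+\Hom_O(VU,VN)$ has finite codimension in $\Hom_O(V_tU,V_tN)$.
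\end{enumerate} \end{Corollary}

\begin{proof} Parts (2) and (3) of Proposition \ref{mod} give (1) and (2), respectively. The cokernel of $\Hom_A(U,N(n))\lra\Hom_A(U,T_n)$ embeds into $\Ext^1_A(U,N)$, so (3) follows from Lemma \ref{V}(2). \end{proof}

\noindent
For $0\ne M\in\cS$ we write $\Lambda_M:=\Lambda(M,M)$, $\Delta:=\End_O(VM)$ and $\Delta_t:=\Delta[t^{-1}]$. Thus $\Delta_t$ is a product of matrix algebras over $k((t))$, one for each $i$ with $V_iM\ne0$.

\begin{Lemma} \label{ord} The algebra $\Lambda_M$ is a finite module over its center $Z$, which is the coordinate ring of a reduced affine curve. Its ring of fractions $B$ is a product of matrix algebras over function fields, and $\Delta_t$ is the product of the completions of $B$ at the places at infinity of $Z$. In particular, there is $y\in Z$ with $yVM=t^{-a}VM$ for some $a>0$, and $\Lambda_M$ is a $k[y]$-order. \end{Lemma}

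\begin{proof} Filter $\Lambda:=\Lambda_M$ by the spaces $\Lambda\cap t^{-n}\Delta$, $n\ge0$. By Corollary \ref{cat}, they are finite-dimensional, with successive quotients $t^{-n}\Delta/t^{1-n}\Delta$ for large $n$. Hence $\Lambda$ is finitely generated of Gelfand--Kirillov dimension one. It spans $\Delta_t$ over $O[t^{-1}]$, so its images in the simple factors of $\Delta_t$ are prime and infinite-dimensional. Thus $\Lambda$ is semiprime. The first assertions now follow from \cite{SSW} and Tsen's theorem.

Each simple factor of $\Delta_t$ defines a place of $Z$. This place lies at infinity, since the image of $\Lambda$ in that factor is unbounded. We obtain a continuous homomorphism $B_\infty\lra\Delta_t$, where $B_\infty$ is the product of the completions at infinity. If a factor of $B_\infty$ were in the kernel, Riemann--Roch would make $\Lambda\cap\Delta$ infinite-dimensional. If the map were not onto, Corollary \ref{cat}(3) would fail. Finally, Riemann--Roch provides $y$. \end{proof}

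\noindent
All these constructions commute with extension of the algebraically closed ground field. Over $\KK$ they also commute with twisting by $\Gamma$, provided the tube system and $M$ are defined over $k$.

\section{Exponential Growth}
We fix $0\ne M\in\cS$ and put $\Lambda:=\Lambda_M$. The following result encodes finite length $\Lambda$-modules in $A$-modules of comparable dimension. A matrix $F\in\Mat_r(\Lambda)$ is called {\it monic of degree} $b\ge0$ if $F(VM)^r=t^{-b}(VM)^r$.

\begin{Proposition} \label{cone} There are an algebra $R$ mapping onto $\Lambda$, an additive functor $\Phi$ from $\modd_A$ to right $R$-modules, and a constant $C$ with the following property. If $F_1\in\Mat_r(\Lambda)$ is monic of degree $b$, then there is an $A$-module $Q$ with
\[ \dim_kQ\le Cr(b+1)\qquad\text{and}\qquad\Phi(Q)\cong\Lambda^r/F_1\Lambda^r.\] \end{Proposition}

\begin{proof} Put $M_\infty:=\bigcup_nM(n)$, $T_n:=M(n)/M$ and $[U,M_\infty]:=\varinjlim_n[U,M(n)]$.

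If $Y$ is $\cE$-free, then restriction $[M(j),Y]\lra[M,Y]$ is injective. Indeed, maps in $\fe(M,Y)$ extend to maps in $\fe(M(j),Y)$, and all maps $T_j\lra Y$ lie in $\fe$. Together with Proposition \ref{mod}(2), this shows that the restrictions $[M(j),M_\infty]\lra[M,M_\infty]$ are bijective. Composition therefore makes $R:=[M,M_\infty]$ an algebra, and
\[ \Psi(Y):=\varprojlim_j\,[M(j),Y]\]
a right $R$-module. The functor $V$ maps $R$ onto $\Lambda$. By Proposition \ref{mod}(3), the kernel $\fn$ consists of classes of endomorphisms of $M$, so it is finite-dimensional.

Call an endomorphism $F$ of $M_\infty^r$ {\it admissible} if $VF$ is monic, of degree $b$ say, and $F(M(n)^r)\subseteq M(n+b)^r$ for all $n$. Every matrix over $R$ with monic image has an admissible representative. To see this, represent it on $M^r$ by Proposition \ref{mod}(3), and extend to $M(n)^r$ by Proposition \ref{mod}(2). Two extensions differ by a map on $T_n^r$, which extends to $T_{n+1}^r$, so they can be chosen compatibly. Let $F$ be admissible of degree $b$.

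\medskip
(a) {\it $F$ is injective, its cokernel $Q$ has dimension $rb\dim_kT_1$, and every map in $\fe(U,Q)$ lifts to a map in $\fe(U,M(b)^r)$.}

\smallskip\noindent
Injectivity follows from Lemma \ref{V}(3). The induced maps $T_n^r\lra(T_{n+b}/T_b)^r$ become invertible under $V$, so they are invertible by (T2). Hence $Q=M(b)^r/FM^r$, which gives the dimension.

Let $g:\Pi\lra Q$, and let $\eta_n\in\Ext^1_A(E_n,M^r)$ be the obstruction to lifting $g|_{E_n}$. As $F\eta_n=0$, the class $\eta_n$ annihilates all maps $M^r\lra\tau E_n$ that factor through $F$. Given $q:M^r\lra\tau E_n$, we have $\tau(u^j)q\equiv u^jq$ modulo $\fe$. By Lemma \ref{V}(3), this map factors through $F$ for large $j$. Thus $\langle\eta_n,q\rangle=\langle\eta_{n+j},\tau(u^j)q\rangle=0$. So every $g|_{E_n}$ lifts to the $\cE$-free module $M(b)^r$. \ \ $\diamond$

\medskip\noindent
Put $\Xi(U):=\varinjlim_nD[M(n),\tau U]\subseteq\Ext^1_A(U,M_\infty)$ and $\Xi:=\varprojlim_j\Xi(M(j))$. These are left $R$-modules.

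\medskip
(b) {\it There is an exact sequence}
\[ 0\lra R^r/FR^r\lra\Psi(Q)\stackrel{\partial}{\lra}\Xi^r\stackrel{F}{\lra}\Xi^r.\]

\smallskip\noindent
By (a), the long exact sequence of $\Hom_A(U,-)$ induces an exact sequence
\[ [U,M_\infty]^r\stackrel{F}{\to}[U,M_\infty]^r\to[U,Q]\to\Ext^1_A(U,M_\infty)^r\stackrel{F}{\to}\Ext^1_A(U,M_\infty)^r.\]
A class in $\Ext^1_A(U,M(n)^r)$ killed by $F$ annihilates $\fe(M(n)^r,\tau U)$, by Lemma \ref{V}(3). So we may replace $\Ext^1_A(U,M_\infty)$ by $\Xi(U)$. Now take $U=M(j)$ and pass to the inverse limit. Exactness is preserved, because the cokernel of the first map is $R^r/FR^r$ for every $j$. \ \ $\diamond$

\medskip
(c) {\it $\Xi$ is finite-dimensional.}

\smallskip\noindent
The module $\tau M(j)$ is $\cE$-free. Hence $\Psi(\tau M(j))$ is a subspace of $[M,\tau M(j)]$, and $\Xi$ is dual to $\varinjlim_j\Psi(\tau M(j))$. It suffices to show that a representative $x:M\lra\tau M(j)$ of an element of this subspace factors through $\tau M$ modulo $\fe$, after increasing $j$.

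Modulo $\fe$, the map $x$ extends to $M(j)$, so $V$ annihilates $\tau(\pi)x:M\lra\tau T_j$. By Lemma \ref{V}(2) we may increase $j$ and assume that $\tau(\pi)x=wq$ with $w\in J(T,\tau T_j)$ and $T\in\cE$. Let $\xi$ be the class of $0\to M\to M(j)\to T_j\to0$. For every $Y$, dualizing the long exact sequence of $\Hom_A(-,Y)$ gives an exact sequence
\[ \oHom(Y,\tau M)\to\oHom(Y,\tau M(j))\to\oHom(Y,\tau T_j)\to D\Hom_A(M,Y),\]
whose last map is $g\mapsto\langle\xi,g\circ-\rangle$. For $Y=T$, this map annihilates $w$. So $w$ lifts to some $\tilde w:T\lra\tau M(j)$ modulo injectives, and $\tilde w\in\fe$. The sequence for $Y=M$ now shows that $x-\tilde wq$ factors through $\tau M$ modulo $\fe$. \ \ $\diamond$

\medskip\noindent
Lift the element $y$ of Lemma \ref{ord} to $\hat y\in R$. By (c), there is a non-zero polynomial $z$ in $\hat y$ with $z\Xi=0$ and $z\fn=0$. Since $Vz$ is not a zero divisor, $zR\cap\fn=0$. Choose an admissible representative of $z$, with cokernel $Q_z$. By (b), $\Psi(Q_z)$ is finite-dimensional and maps onto $\Xi$.

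A one-sided ideal of finite codimension contains a two-sided one of finite codimension. So there is an ideal $\fa_1\subseteq zR\cap Rz$ of finite codimension that annihilates $\Psi(Q_z)$. Its image in $\Lambda$ contains a non-zero multiple $c\in k[y]$ of the polynomial $Vz$. Let $\fa$ be the preimage of $c\Lambda$ in $\fa_1$. Then $V$ maps $\fa$ isomorphically onto $c\Lambda$. We define
\[ \Phi(Y):=\Psi(Y)\fa.\]

Given $F_1$, let $F\in\Mat_r(\fa)$ satisfy $VF=cF_1$. Then $F=F_0z$ with $VF_0$ monic. Represent $F$ by the composite of admissible representatives, and let $Q$ be its cokernel. Then $F_0$ induces a map $\theta:Q_z^r\lra Q$ that is compatible with the connecting maps $\partial$. Hence
\[ \Psi(Q)=R^r/FR^r+\theta\,\Psi(Q_z)^r.\]
Multiplication by $\fa$ kills the second summand. Therefore $\Phi(Q)=\fa^r/FR^r\cong c\Lambda^r/cF_1\Lambda^r$, where $\fa^r$ denotes the direct sum of $r$ copies. The bound on $\dim_kQ$ follows from (a). \end{proof}

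\noindent
Suppose now that $\Lambda$ is not hereditary. Then its completion $\hat\Lambda$ at $s:=y-\alpha$ is not hereditary for some $\alpha\in k$. The algebra $\hat\Lambda[s^{-1}]$ is a product of matrix algebras over fields of Laurent series.

\begin{Lemma} \label{loc} There are a finitely generated projective right $\hat\Lambda$-module $P$, an order $\Omega'\supseteq\Omega:=\End(P)$, an idempotent $e\ne0,1$ of $\Omega'$, and $\ell\ge1$ with $s^\ell\Omega'\subseteq s\Omega$, such that the rings
\[ \Omega^+:=\{x\in\Omega\ ;\ (1-e)xe\in s^\ell\Omega'\},\qquad\Omega^-:=\{x\in\Omega\ ;\ ex(1-e)\in s^\ell\Omega'\}\]
are local. \end{Lemma}

\begin{proof} In each of the following cases, we take any $\ell$ with $s^\ell\Omega'\subseteq s\Omega$. We must exclude non-trivial idempotents in $\Omega^\pm$.

Suppose first that $\End(P)[s^{-1}]$ is not a field for some indecomposable projective $P$. Take a maximal order $\Omega'$ and any non-trivial idempotent $e\in\Omega'$. Here $\Omega$ itself is local.

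Suppose next that some indecomposable projective $P_0$ has as its endomorphism ring a commutative domain $S$ that is not normal. Let $S'$ be the normalization and $\omega\in S'\smallsetminus S$. Take $P=P_0^2$ and $\Omega'=\Mat_2(S')$, and let the image and kernel of $e$ be spanned by the columns $(1,\omega)$ and $(1,\omega+1)$. If $x\in\Omega^+$ is a non-trivial idempotent, then $x$ or $1-x$ annihilates $(1,\omega)$ modulo $s^\ell$. One of its rows $(a,b)\in S^2$ contains a unit, and $a+b\omega\in s^\ell S'\subseteq sS$. This forces $b$ to be a unit and $\omega\in S$, a contradiction. The same argument applies to $\Omega^-$.

Otherwise, all indecomposable projectives have discrete valuation rings as endomorphism rings. We view them as lattices in the simple $\hat\Lambda[s^{-1}]$-modules. If the projective lattices in each simple module formed a chain, $\hat\Lambda$ would be hereditary. So some sum $P$ of two indecomposable projectives has
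\[ \Omega\cong\begin{pmatrix}S&\mathfrak m\\ \mathfrak m^a&S\end{pmatrix}\subseteq\Mat_2(S)=:\Omega',\qquad a\ge1,\]
for a discrete valuation ring $(S,\mathfrak m)$. Let the image and kernel of $e$ be spanned by $(1,1)$ and $(1,\kappa)$, where $\kappa\in k\smallsetminus\{0,1\}$. Then all elements of $\Omega^\pm$ are scalar matrices modulo $\mathfrak m$. \end{proof}

\begin{Theorem} \label{her} Let $A$ be tame. If $\Lambda_M$ is not hereditary for some $M\in\cS$, then $A$ has exponential growth. \end{Theorem}

\begin{proof} We choose the data of Proposition \ref{cone} and Lemma \ref{loc} over $k$, and then extend scalars to $\KK$. They retain their properties, and $\Phi$ commutes with $\Gamma$.

Let $w\in\{1,2\}^r$ be a word that is not a proper power, and let $\zeta\in\KK\smallsetminus k$. Let $C_\zeta$ be the matrix of the cyclic permutation $(1\,2\cdots r)$ with one entry $1$ replaced by $\zeta$. Put $e':=1-e$ and
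\[ F(w,\zeta):=\diag(s^{\ell w_1},\ldots,s^{\ell w_r})\,e+s^{3\ell}C_\zeta\,e'\in\Mat_r(s\Omega).\]
This is a minimal projective presentation of its cokernel $Z(w,\zeta)$.

\medskip
(a) {\it $Z(w,\zeta)$ is indecomposable. If $Z(w,\zeta)\cong Z(w',\zeta')$, then $w'$ is a rotation of $w$ and $\zeta'=\zeta$.}

\smallskip\noindent
A homomorphism lifts to $g,h\in\Mat_r(\Omega)$ with $gF(w,\zeta)=F(w',\zeta')h$. The off-diagonal blocks of this equation, taken with respect to $e$ and $e'$, show that $g\in\Mat_r(\Omega^+)$ and $h\in\Mat_r(\Omega^-)$. Let $\bar g,\bar h\in\Mat_r(\KK)$ be their reductions modulo the radicals of these local rings. An element of $\Omega^\pm$ is block triangular modulo $s\Omega'$. Its residue is therefore the unique eigenvalue of each of its two diagonal blocks modulo $s\Omega'$. The diagonal blocks of our equation now yield $\bar gC_\zeta=C_{\zeta'}\bar h$ and
\[ \bar g_{ij}=\bar h_{ij}\ \text{ if }w'_i=w_j,\qquad\bar g_{ij}=0\ \text{ if }w'_i>w_j,\qquad\bar h_{ij}=0\ \text{ if }w'_i<w_j.\]
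Over $\KK[[a,b]]/(ab)$, replace the zero entries $\bar g_{ij}$ of the second kind by $a\bar h_{ij}$, and the zero entries $\bar h_{ij}$ of the third kind by $a\bar g_{ij}$. The resulting matrices define a homomorphism from the cokernel of $\diag(a^{w_i})+bC_\zeta$ to that of $\diag(a^{w'_i})+bC_{\zeta'}$, which acts on the tops by $\bar g$.

These cokernels are band modules. By \cite{GP}, they are indecomposable and determine their parameter and their word up to rotation. This proves the second claim. It also shows that, for an endomorphism of $Z(w,\zeta)$, the matrix $\bar g$ is invertible or nilpotent. The endomorphism itself then has the same property. \ \ $\diamond$

\medskip
(b) {\it There is a constant $C'$ such that $Z(w,\zeta)$ is the $s$-primary part of $\Phi(Q)$ for some $A_\KK$-module $Q$ of dimension at most $C'r$.}

\smallskip\noindent
Write $P$ as a summand of $\hat\Lambda^m$, and extend $F(w,\zeta)$ by the identity to a square matrix $F$ of size $rm$. Then $s^{4\ell}F^{-1}$ is integral, so changing $F$ modulo $s^{4\ell+1}$ does not change its cokernel. Modulo $s^{4\ell+1}$, the entries of $F$ can be taken from a fixed finite-dimensional subspace of $\Lambda\otimes_k\KK$. Adding a fixed large power of $s$ times the identity gives a monic matrix $F_1$, of degree independent of $r$, $w$ and $\zeta$. Apply Proposition \ref{cone}. \ \ $\diamond$

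\medskip\noindent
By (a) and (b), $Z(w,\zeta)$ is the $s$-primary part of $\Phi(N)$ for an indecomposable summand $N$ of $Q$. Twisting $Z(w,\zeta)$ by $\sigma\in\Gamma$ gives $Z(w,\sigma\zeta)$. Hence $N$ is moving, and its orbit determines $w$ up to rotation. For $r\ge4$ there are at least $2^r/(2r)$ rotation classes of such words. Lemma \ref{orb} gives $\beta_A(C'r)\ge2^r/(2r)$. \end{proof}

\section{Weighted Curves}
In this section $A$ is tame and does not have exponential growth. The same then holds for $A^{\rm op}$ and $A_\KK$. By Theorem \ref{her}, all orders $\Lambda_M$ of all tube systems are hereditary.

\begin{Proposition} \label{one} If $M\in\cS$ is indecomposable, then $V_iM\ne0$ for exactly one $i\in I$. \end{Proposition}

\begin{proof} The hereditary order $\Lambda_M$ is a product of prime orders. Its central idempotents lie in $\Lambda_M\cap\Delta=V(\End_A(M))$, which is local. So $\Lambda_M$ is prime. Its center is the coordinate ring of a smooth irreducible curve, with one point $\infty_i$ at infinity for each $i$ with $V_iM\ne0$. These $V_iM$ all have the same rank $m$.

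Suppose that two indices $i\ne j$ occur. Let $M^i(n)$ be the modification of $M$ that replaces $V_iM$ by $t^{-n}V_iM$. By Riemann--Roch there is a constant $c$ such that, for each $n$, some non-zero function vanishes to order at least $n$ at $\infty_i$, has a pole of order at most $n+c$ at $\infty_j$, and has no other poles. By Corollary \ref{cat}, this function is induced by a homomorphism $M^i(n)\lra M^j(n+c)$. Lemma \ref{V}(3) shows that this homomorphism is injective. For every module $Y$ we have
\[ \hom(Y,M^i(n))=m\hom(Y,E^i_n)+O(1).\]
It follows that $\rho_i\le\rho_j$. By symmetry $\rho_i=\rho_j$, contradicting (T3). \end{proof}

\begin{Proposition} \label{cog} Let $\cG_0$ be a finite set of generic modules. There are a subset $I\subseteq\cG_0$ with $|I|\le n_A$ and a tube system over $k$, indexed by $I$, such that $G[\zeta,1]$ embeds into a power of $\Pi\otimes_k\KK$ for all $G\in\cG_0\smallsetminus I$ and $\zeta\in\KK\smallsetminus k$. \end{Proposition}

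\begin{proof} We prove that $G[\zeta,1]$ can be made a factor module of some $T\otimes_k\KK$ with $T\in\cE$. The same argument for $A^{\rm op}$, with the dual bimodules and the dual tube system, gives the assertion.

Choose a tube system indexed by $\cG_0$ as in Proposition \ref{tubes}. Let $I\subseteq\cG_0$ be minimal such that the tubes indexed by $I$ generate $\Pi^G$ for all $G\in\cG_0$. From now on $\cE$, $\Pi$, $\fj$ and $V$ refer to the system indexed by $I$.

\medskip
(a) {\it For $i\in I$ we have $\Pi^i\not\subseteq\fj\Pi$.}

\smallskip\noindent
Let $U\subseteq\Pi$ be the sum of the images of all maps from the tubes indexed by $I\smallsetminus\{i\}$. It is stable under $\End_A(\Pi)$. If $\Pi^i\subseteq\fj\Pi$, then $\Pi=U+\fj\Pi$, whence $\Pi=U$. For $G\notin I$, maps $E^i_n\lra\Pi^G$ extend to $\Pi^i$ by Lemma \ref{ext}. So $i$ could be removed from $I$, a contradiction. \ \ $\diamond$

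\medskip
(b) {\it We have $|I|\le n_A$.}

\smallskip\noindent
By (a), there are non-zero maps $\varphi_i:\Pi\lra\Pi^i\lra S_i$ to simple modules with $\varphi_i(\fj\Pi)=0$. Suppose that $S_i=S_j$ for some $i\ne j$. For large $n$, the map $\varphi_i$ does not vanish on the kernel of $\varphi_i+\varphi_j:E^i_n\oplus E^j_n\lra S_i$. Choose an indecomposable summand $M$ of this kernel with $\varphi_i(M)\ne0$. Then $\varphi_j(M)\ne0$ as well. Hence neither of the projections $M\lra\Pi^i$ and $M\lra\Pi^j$ lies in $\fj\Hom_A(M,\Pi)$. Thus $V_iM\ne0\ne V_jM$. In particular $M\notin\cE$, so $M\in\cS$, contradicting Proposition \ref{one}. \ \ $\diamond$

\medskip\noindent
Let $G\notin I$, and let $U\subseteq X_G$ be the sum of the images of all maps from $\cE$. This is a sub-bimodule. By Lemma \ref{ext}, every map $T\lra E^G_n$ with $T\in\cE$ lifts to an element of
\[ \Hom_A(T,X_G\otimes k[[t]])=\Hom_A(T,X_G)\otimes k[[t]].\]
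Since $\cE$ generates $\Pi^G$, it follows that $(X_G/U)\otimes k((t))/k[[t]]=0$. So $X_G/U$ is a torsion module over $k[x]_f$. Hence there is a bimodule map $T\otimes_kk[x]_f\lra X_G$ with $T\in\cE$ and torsion cokernel. Its specialization at $x=\zeta$ is onto. \end{proof}

\noindent
We recall some facts on curves, see \cite{RV,Ku,GL}. Let $\cA$ be a hereditary order on a smooth projective curve $C$ of genus $g$. Its weight $p_c$ at $c\in C$ is the number of indecomposable projective modules over its completion at $c$. The coherent $\cA$-modules form the hereditary category of coherent sheaves on the weighted curve $\XX=(C,p)$. The kernel of the map from $K_0(\XX)$ to the numerical Grothendieck group is the divisible group ${\rm Pic}^0(C)$. We denote the Euler form by $(-,-)$ and put
\[ \chi(\XX):=2-2g-\sum_c(1-1/p_c).\]
\begin{enumerate}
\item[(W1)] If $\chi(\XX)>0$, every indecomposable vector bundle is stable \cite{GL}.
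\item[(W2)] If $\chi(\XX)=0$, then $\XX$ is an elliptic curve or a tubular weighted projective line, and every indecomposable bundle is semistable. The numerical classes fixed by $\tau$ form a group $\cR\cong\ZZ^2$, on which rank and degree are independent and the Euler form is alternating and non-degenerate. Up to finitely many, the indecomposable bundles of a class in $\cR$ of positive rank are parametrized by one irreducible curve. Other classes contain only finitely many \cite{At,LM}. Hence the orbits of moving indecomposable bundles on $\XX_\KK$ correspond bijectively to the classes in $\cR$ of positive rank.
\item[(W3)] If $\chi(\XX)<0$, some bundle $\cF$ has $(\cF,\cF)<0$. Indeed, if $q$ is a common multiple of the weights, then $\cF=\bigoplus_{j=1}^q\tau^j\mathcal O$ has $(\cF,\cF)=q^2\chi(\XX)/2$.
\end{enumerate}

Fix a tube system, and put $\cS_i:=\{N\in\cS\ ;\ VN=V_iN\}$. For $0\ne M\in\cS_i$, the order $\Lambda_M$ has a single point $\infty$ at infinity. Gluing $\Lambda_M$ and $\Delta$ gives a hereditary order $\cA_M$, and thus a weighted curve $\XX_M$. A bundle on $\XX_M$ amounts to a finitely generated projective right $\Lambda_M$-module $P$, its {\it affine part}, together with a lattice in $P\otimes_{\Lambda_M}V_tM$.

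Let $\cS(M)$ consist of those $N\in\cS_i$ that are summands of powers of $M$ in the category of Corollary \ref{cat}. It is closed under modifications and direct summands. The rule
\[ \cV N:=(\Lambda(M,N),VN)\]
defines a functor from $\cS(M)$ to bundles on $\XX_M$, with $\cV M=\cA_M$. It is full by Corollary \ref{cat}(2), and it annihilates no non-zero object. Consequently, it preserves indecomposability and non-isomorphy.

\begin{Lemma} \label{real} Let $0\ne M\in\cS_i$. Then the following statements hold:
\begin{enumerate}
\item Every bundle generated by $\cA_M$ is isomorphic to some $\cV N$.
\item There is a linear form $\delta$ on the numerical Grothendieck group of $\XX_M$ with $\dim_kN=\delta(\cV N)$ for all $N\in\cS(M)$.
\item $\chi(\XX_M)\ge0$.
\end{enumerate} \end{Lemma}

\begin{proof} (1) A surjection $\cA_M^r\lra\cF=(P,L)$ splits on affine parts, say $\Lambda_M^r=P\oplus P'$. If $L'$ is a sufficiently large lattice for $P'$, then $L\oplus L'\supseteq(VM)^r$. So $\cF$ is a summand of $\cV((M^r)_{L\oplus L'})$. Since $\cV$ is full, the corresponding idempotent lifts.

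(2) Normalize the degree so that the simple sheaf at $\infty$ has degree $1$. Its values lie in $\frac1q\ZZ$ for some $q$. The additive function
\[ \theta(N):=\dim_kN-(\dim_kE^i_1)\deg\cV N\]
is unchanged by modifications. Two modules with isomorphic affine parts have modifications with isomorphic bundles, and these modifications are then isomorphic. Thus $\theta(N)$ depends only on the affine part. By (1), every projective module occurs as an affine part. So $\theta$ defines a homomorphism $K_0(\Lambda_M)\lra\frac1q\ZZ$, and dimension extends to a homomorphism $K_0(\XX_M)\lra\frac1q\ZZ$. This homomorphism vanishes on the divisible group ${\rm Pic}^0(C)$.

(3) Otherwise, (W3) provides a class $v$ of bundles with $(v,v)<0$. The stack of bundles of class $v$ is smooth of dimension $-(v,v)$. Let $\cF$ be the bundle on $\XX_\KK$ given by a generic point. Every field of definition of $\cF$ has transcendence degree at least $\dim\End(\cF)-(v,v)$ over $k$. This exceeds the number of indecomposable summands of $\cF$. On the other hand, a twist of $\cF$ is generated by $\cA_M$. By (1), applied over $\KK$, and Lemma \ref{orb}, each of its indecomposable summands is defined over a field of transcendence degree at most one. This is a contradiction. \end{proof}

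\begin{Proposition} \label{zero} Let $0\lra W\stackrel{f}{\lra}W'\lra W\lra0$ be an almost split sequence with $W\in\cS_i$ and $W'$ indecomposable. Then $M:=W\oplus W'$ lies in $\cS_i$, and we have $\chi(\XX_M)=0$ and $\cS(M)=\cS_i$. \end{Proposition}

\begin{proof} All maps $W\lra\Pi$ extend along $f$. Hence $W'$ embeds into a power of $\Pi$, and $0\lra VW\lra VW'\lra VW$ is exact. So $W'\in\cS_i$.

Suppose that the last map is zero, so that $Vf$ is bijective. The inclusion $W\lra W(1)$ does not split, so it factors through $f$. Thus $(Vf)^{-1}\in\Lambda(W',W)$. By Corollary \ref{cat}(2), there is $g:W'\lra W$ with $V(gf)=1$. Then $gf$ is invertible, which is absurd.

We conclude that there are non-zero maps in both directions between the non-isomorphic indecomposable bundles $\cV W$ and $\cV W'$. They cannot both be stable. By (W1) and Lemma \ref{real}(3), $\chi(\XX_M)=0$.

For $N\in\cS_i$, the order $\cA_M$ is a corner $\varepsilon\cA_{M\oplus N}\varepsilon$. So $\XX_{M\oplus N}$ has the same underlying curve as $\XX_M$, and weights at least as large. Since $\chi(\XX_{M\oplus N})\ge0$, the weights agree. Thus $\varepsilon$ is a full idempotent, which means that $N\in\cS(M)$. \end{proof}

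\section{Counting Families}
\subsection{Proof of the Theorem}
The three cases exclude each other. Suppose that $A$ is neither domestic nor of exponential growth. Let $\cG$ be the countably infinite set of generic modules, and $\cG_m$ the finite subset of those of endolength at most $m$.

Apply Proposition \ref{cog} to $\cG_m$. Number the elements of $I$ by $1,\ldots,|I|$, and extend the tube system to $\KK$. Let $G\in\cG_m\smallsetminus I$ and $\zeta\in\KK\smallsetminus k$. By Proposition \ref{one}, the moving module $G[\zeta,1]$ lies in some $\cS_i$. The index $i$ is independent of $\zeta$, because $\Gamma$ preserves $\cS_i$. By Lemma \ref{ext}, applied to the tube of $G[\zeta,1]$, maps to $\Pi$ extend along $G[\zeta,n]\subseteq G[\zeta,n+1]$. It follows inductively that all $G[\zeta,n]$ lie in $\cS_i$. We give $G$ the color $i$, and the elements of $I$ the color $0$. This defines a coloring
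\[ c_m:\cG_m\lra\{0,1,\ldots,n_A\}.\]

Suppose that a color $i\ge1$ occurs, say $c_m(G_0)=i$. Pick $\zeta_0\in\KK\smallsetminus k$, and apply Proposition \ref{zero} to $W=G_0[\zeta_0,1]$. We obtain a weighted curve $\XX$ with $\chi(\XX)=0$, defined over the algebraic closure $k_1$ of $k(\zeta_0)$, and a full functor $\cV$ from $\cS_i$ to bundles on $\XX_\KK$. This functor commutes with $\Gamma_1:=\Aut(\KK/k_1)$. By Lemma \ref{orb}, the infinite $\Gamma_1$-orbits of indecomposable modules are the sets $\{G[\zeta,n]\ ;\ \zeta\notin k_1\}$, so they are still counted by $\mu_A$.

\medskip
(a) {\it Let $e$ be the endolength of $G_0$. For every $d$, at most $2ed+1$ pairs $(G,n)$ with $c_m(G)=i$ have dimension $d$.}

\smallskip\noindent
Distinct pairs give distinct infinite orbits of indecomposable bundles. By (W2) and Lemma \ref{real}(2), they give distinct classes $v\in\cR$ with $\delta(v)=d$. Let $v_0\in\cR$ be the class of the pair $(G_0,1)$, so that $\delta(v_0)=e$. As $\cV$ is full, both $(v_0,v)$ and $(v,v_0)=-(v_0,v)$ are bounded above by dimensions of $\Hom$-spaces between modules of dimensions $e$ and $d$. Thus $|(v_0,v)|\le ed$.

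The integer $(v_0,v)$ determines $v$. Indeed, $(v_0,v-v')=0$ makes $v-v'$ a rational multiple of $v_0$, and then $\delta(v-v')=0$ gives $v=v'$. \ \ $\diamond$

\medskip
(b) {\it We have $\mu_A(d)=O(d)$.}

\smallskip\noindent
By a diagonal argument, there is a coloring $c:\cG\lra\{0,\ldots,n_A\}$ that agrees with some $c_m$ on any given finite subset. At most $n_A$ generic modules have $c(G)=0$. For each color $i\ge1$ taken by $c$, fix $G_i$ with $c(G_i)=i$. Let $e$ bound the endolengths of these $G_i$. Given $d$, choose $m$ such that $c_m=c$ on $\cG_d$ and on the $G_i$. Then (a) yields
\[ \mu_A(d)\le n_A+n_A(2ed+1),\]
and $e$ does not depend on $d$. \ \ $\diamond$

\medskip
(c) {\it There is $c'>0$ with $\beta_A(d)\ge c'd^2$ for large $d$.}

\smallskip\noindent
Choose $m$ with $|\cG_m|>n_A$, so that some color $i\ge1$ occurs. By Serre duality, all semistable bundles of sufficiently large slope on the corresponding curve are generated by $\cA_M$. By Lemma \ref{real} and (W2), each $v$ in a fixed open cone of $\cR\cong\ZZ^2$ therefore gives an infinite orbit of indecomposable modules of dimension $\delta(v)$. Distinct $v$ give distinct orbits. Since $\delta$ is linear, the claim follows. \ \ $\diamond$

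\medskip\noindent
This completes the proof. \hfill$\square$

\subsection{Extensions of algebras}
Following \cite{Fa}, an extension $A\!:\!B$ is {\it split} if $B$ is a bimodule summand of $A$, and {\it separable} if the multiplication $A\otimes_BA\lra A$ has a bimodule section. Our Theorem removes the summand $1$ from the bounds $\gamma_B\le\gamma_A+1$ and $\gamma_A\le\gamma_B+1$ proved there. The domestic case is known, cf.\ \cite{Pe}.

\begin{Corollary} Let $A\!:\!B$ be an extension of finite-dimensional algebras.
\begin{enumerate}
\item If it is split and $A$ has polynomial growth, then $\gamma_B\le\gamma_A$.
\item If it is separable and $B$ has polynomial growth, then $\gamma_A\le\gamma_B$.
\end{enumerate} \end{Corollary}

\begin{proof} (1) By \cite{Fa}, $B$ has polynomial growth, so $\gamma_B\le2$. We may thus assume $\gamma_A\le1$. Induction and restriction preserve finite endolength. A module of finite endolength is a direct sum of copies of finitely many indecomposables with local endomorphism rings \cite{CB2}. A generic $B$-module $G$ is a summand of $A\otimes_BG$, and hence of the restriction of a generic $A$-module. So $B$ has finitely many generic modules, and none if $A$ has none. Now apply Theorem \ref{CB}(3).

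(2) Interchange induction and restriction. \end{proof}

\end{document}
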